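\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\mathsf i}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathscr D}
\newcommand{\mk}{m_{\mathrm{KPZ}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
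\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The $5/3$-L\'evy heat mode]{The $5/3$-L\'evy heat mode of a weakly anharmonic chain with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Fermi--Pasta--Ulam--Tsingou chain in equilibrium, with anharmonicity of strength $\ve$ and random exchanges of neighboring momenta. We prove that on the space scale $\ve^{-4}$ and the time scale $\ve^{-6}$ the energy fluctuations converge to an Ornstein--Uhlenbeck process, whose symbol is given by the two-point function of the stochastic Burgers equation. The symbol behaves like $|\theta|^{3/2}$ at large wave numbers and like $|\theta|^{5/3}$ at small ones. On scales slightly larger than $\ve^{-4}$ we obtain the $5/3$-L\'evy heat mode predicted by nonlinear fluctuating hydrodynamics, with an explicit amplitude that does not depend on the noise. The proof uses a martingale decomposition in which the energy is corrected by polynomials of high degree in the sound modes. These polynomials approximately solve a resolvent equation for the Burgers generator on the imaginary axis.
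\end{abstract}

\keywords{Anomalous heat transport, nonlinear fluctuating hydrodynamics, stochastic Burgers equation}
\subjclass[2020]{60K35, 60H15, 82C70}
\maketitle

\section{Introduction}

An unpinned chain of anharmonic oscillators conserves volume, momentum and energy. Its equilibrium time correlations accordingly have two traveling sound peaks and a heat peak at rest. The nonlinear fluctuating hydrodynamics of van Beijeren \cite{vB} and Spohn \cite{Sp} predicts their shapes. For a generic potential, the sound peaks have width $t^{2/3}$ and belong to the KPZ class. The heat peak has width $t^{3/5}$ and is the density of a symmetric $5/3$-stable law. The second prediction is the one that replaces Fourier's law: it says that heat is transported by $(-\partial_x^2)^{5/6}$. Recent accounts of the numerical evidence and of the open problems are \cite{LLP,CD}. Doyon \cite{Do} obtained the exponents as bounds, under clustering assumptions on the dynamics.

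The rigorous scaling limits concern chains with a conservative noise, a class of models studied in \cite{BBO}. For harmonic interactions the energy follows a $3/2$-stable law \cite{JKO,BGJ}. For the Bernardin--Stoltz model, which has two conserved quantities, this law survives a sufficiently weak nonlinearity \cite{BGJS,GH}. Hayashi and Olla \cite{HO} study the chain with momentum exchange and potential $\ve^{-2}V(\ve r)$. They show that on the space scale $\ve^{-2}$ the sound modes converge to two stochastic Burgers equations, and they point out that on this scale the energy still behaves as in the harmonic chain. To our knowledge, the $5/3$-L\'evy heat mode has not been derived from an anharmonic chain in any scaling regime. (The same exponent arises for charged harmonic oscillators in a magnetic field \cite{SSS}, where it comes from the dispersion relation.)

In this article we derive it for the model of \cite{HO}. Sound waves of wavelength $\ve^{-2}$ live for a time $\ve^{-4}$, so they carry energy over a distance $\ve^{-4}$. We prove that this is the scale at which the heat mode leaves the harmonic class, and we identify the limit there (Theorem~\ref{thm:cross}). Its symbol interpolates between the exponents $3/2$ and $5/3$ (Theorem~\ref{thm:symbol}). It follows that on a ring of $N$ sites, if $\ve N^{1/4}$ diverges slowly enough, the energy field on the time scale $\ve^{2/3}N^{5/3}$ converges to the stationary solution of
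\begin{equation}\label{eq:main}
\partial_t\mathcal E=-\kappa(-\partial_x^2)^{5/6}\mathcal E+\sqrt{2\kappa}\,(-\partial_x^2)^{5/12}\dot W,
\qquad
\kappa=\frac{4\,\Gamma(1/3)}{3\sqrt3}\,\mk\,\Big|\frac{V'''(0)}2\Big|^{-2/3}
\end{equation}
(Theorem~\ref{thm:53}). Here $V''(0)=1$, and $\mk\approx0.5105$ is the second moment of the KPZ scaling function. The intensity of the microscopic noise does not appear in $\kappa$.

Convergence of the sound modes does not imply this result. The heat mode moves on the time scale $\ve^{-6}$, which is far beyond the Burgers time $\ve^{-4}$, and errors that are harmless for the sound modes can accumulate. We therefore work with the generator. We subtract from the energy a polynomial in the sound modes, which represents the mechanical energy still carried by long waves, and we show that the difference satisfies a closed linear equation. For harmonic chains a quadratic correction suffices \cite{BGJ}. Here the degree must grow with the required precision.

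Several ingredients come from earlier work. From \cite{HO} we take two devices: adding a small multiple of the energy to the sound modes, and using the Hamiltonian flow to displace a factor $V'(r_j)$. The second-order Boltzmann--Gibbs principle originates in \cite{GJ}. The Fock space description of the Burgers generator is that of \cite{GP20}, and the truncation in the degree follows \cite{LY,HTV}. The low-frequency analysis uses \cite{BQS,BCFV,CG,GK}. No theorem of \cite{HO} is used.

Section~\ref{sec:model} contains the model and the statements. Section~\ref{sec:mart} derives the martingale decomposition from three propositions. The two that concern the chain are proved in Sections~\ref{sec:bg}--\ref{sec:equi}, and the limit is identified in Section~\ref{sec:limit}. The appendices concern only the stochastic Burgers equation: Appendix~\ref{app:corr} constructs the correctors, and Appendix~\ref{app:kpz} finds the asymptotics of the symbol.

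\subsection*{Notation}
We set $\hat f(\xi)=\int f(x)e^{-\ii\xi\cdot x}dx$, and $\cZ$ is the space of functions $f$ on $\R$ with $\hat f\in C_c^\infty$. A bar denotes centering and a star denotes complex conjugation. For random variables, $\|X\|$ is the $L^2$-norm and $\langle X,Y\rangle=E[XY^*]$. A bound involving a constant $C_p$ is meant to hold for every $p\ge1$.

\section{Model and Results}\label{sec:model}

\subsection{Microscopic Dynamics}
\begin{assumption}
$V$ is a real polynomial, $V(r)=\frac12r^2+\frac a3r^3+O(r^4)$ as $r\to0$, and $V(r)>0$ for $r\ne0$.
\end{assumption}
This includes the FPUT potential $\frac12r^2+\frac a3r^3+\frac b4r^4$ with $b>2a^2/9$. For $j\in\Z/N\Z$, let $r_j$ be the stretch and $p_j$ the momentum. Put
\[
V_\ve(r)=\ve^{-2}V(\ve r),\qquad v_j=V_\ve'(r_j),\qquad e_j=\tfrac12p_j^2+V_\ve(r_j),\qquad d_j=p_j-p_{j+1}.
\]
Let $\nabla_jf$ be the increment of $f$ when $p_j$ and $p_{j+1}$ are exchanged. We call $f$ \emph{odd at $j$} if this exchange reverses its sign. For a fixed $\gamma>0$ the generator is $L=A+S$, where
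\[
A=\sum_j\big((p_j-p_{j-1})\partial_{r_j}+(v_{j+1}-v_j)\partial_{p_j}\big),\qquad S=\frac\gamma2\sum_j\nabla_j .
\]
The dynamics is defined for all times because the energy is conserved. Note that
\begin{equation}\label{eq:current}
Ae_j=p_jv_{j+1}-p_{j-1}v_j .
\end{equation}
We denote by $\tau_j$ the shift, so that $\tau_jp_0=p_j$.

\subsection{Equilibrium Measure}
The process starts from the invariant product measure proportional to $\prod_je^{-e_j}dr_jdp_j$. Up to a change of variables, this is the chain with the fixed potential $V$ at temperature $\ve^2$ and zero tension. Since $V_\ve(r)\ge cr^2$, each moment of $r_0$ differs from its standard Gaussian value by $O(\ve)$. In particular $\Var(e_0)\to1$ as $\ve\to0$. We also have $E[v_jf]=E[\partial_{r_j}f]$ and $E[p_jf]=E[\partial_{p_j}f]$.

The operator $A$ is antisymmetric and $S$ is symmetric. Let $\|f\|_1^2=\frac\gamma4\sum_j\|\nabla_jf\|^2$, and let $\|\cdot\|_{-1}$ be the dual norm. For an integer scaling parameter $n$ and a fixed $T>0$, put
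\[
\tn Z=\sup_{t\le T}\Big\|\int_0^tZ(n^3s)\,ds\Big\| .
\]
For polynomials $Z$ and $U$ we have
\begin{equation}\label{eq:KV}
\tn Z\le T\|Z\|,\qquad \tn Z\le Cn^{-3/2}\|Z\|_{-1},\qquad \tn{AU}\le2n^{-3}\|U\|+Cn^{-3/2}\|U\|_1 .
\end{equation}
The second bound is the Kipnis--Varadhan inequality \cite[Lemma 2.4]{KLO}. The third follows from it and from Dynkin's formula, because $AU=LU-SU$.

\subsection{Main Results}
Let $D=\gamma/4$. For $G\in\R$, let $\phi_t$ be the Cole--Hopf solution on $\R$ of
\begin{equation}\label{eq:SBE}
\partial_t\phi=D\partial_x^2\phi-G\partial_x\phi^2+\sqrt{2D}\,\partial_x\dot W,
\end{equation}
started from its invariant law, the standard white noise. Its two-point function $\mathsf S_G(t,dx)=E[\phi_t(x)\phi_0(0)]dx$ is a symmetric probability measure. For $G\neq0$ its second moment
\[
m_G(t)=\int x^2\,\mathsf S_G(|t|,dx)
\]
is of exact order $|t|^{4/3}$ for large $|t|$ \cite{BQS}. Let $\mu_G$ be the Fourier transform of the distribution $\frac12m_G''$. We show in Appendix~\ref{app:corr} that $\mu_G$ is a continuous function away from the origin. For $\theta\ne0$ define
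\begin{equation}\label{eq:Lambda}
\Lambda_G(\theta)=\frac{\theta^2}{4G^2}\big(\mu_G(\theta)-2D\big)\quad(G\ne0),\qquad
\Lambda_0(\theta)=\frac{|\theta|^{3/2}}{2\sqrt\gamma}.
\end{equation}

For $k\in\frac{2\pi}N\Z$, let $\hat e(k,t)=N^{-1/2}\sum_je^{-\ii kj}\,\overline{e_j}(t)$. Complex Brownian motions are normalized by $E|B_t|^2=t$.

\begin{theorem}\label{thm:cross}
Let $n\to\infty$, and let $\ve$, $N$ and $k_1,\dots,k_d\in\frac{2\pi}N\Z$ depend on $n$ in such a way that
\[
\ve\sqrt n\to s\in[0,\infty),\qquad n^2k_l\to\theta_l,\qquad 0<\theta_1<\dots<\theta_d<\infty .
\]
Put $G=as/(2\sqrt2)$. Then the processes $\hat e(k_l,n^3t)$, $1\le l\le d$, converge jointly, in the sense of finite-dimensional distributions, to independent stationary complex Ornstein--Uhlenbeck processes
\[
dX_l=-\Lambda_G(\theta_l)X_l\,dt+\sqrt{2\Lambda_G(\theta_l)}\,dB_l .
\]
\end{theorem}

The hypotheses force $N\ge cn^2$, but they impose no upper bound on $N$. The case $s=0$ gives the harmonic $3/2$-L\'evy behavior whenever the wavelength is large and much smaller than $\ve^{-4}$.

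Let $g(w)$ be the variance of the Baik--Rains distribution with parameter $w$, in the normalization $g(w)\sim2|w|$. The KPZ scaling function is $f_{\mathrm{KPZ}}=g''/4$ \cite{PS}. Put
\[
\mk=\int w^2f_{\mathrm{KPZ}}(w)\,dw=\frac12\int\big(g(w)-2|w|\big)dw,\qquad c_*=\frac{4\,\Gamma(1/3)}{3\sqrt3}\,\mk\approx1.053 .
\]

\begin{theorem}\label{thm:symbol}
The function $\Lambda_G(\theta)$ is positive and continuous in $(G,\theta)$ for $\theta\neq0$. If $G\ne0$, then
\[
\Lambda_G(\theta)\sim\frac{|\theta|^{3/2}}{2\sqrt\gamma}\quad(|\theta|\to\infty),\qquad
\Lambda_G(\theta)\sim c_*\big(2\sqrt2\,|G|\big)^{-2/3}|\theta|^{5/3}\quad(\theta\to0).
\]
\end{theorem}

\begin{theorem}\label{thm:53}
Assume $a\ne0$. There is a sequence $K_N\to\infty$ with the following property. If $\ve=\ve_N$ satisfies $\ve N^{1/4}\to\infty$ and $\ve N^{1/4}\le K_N$, then the energy fluctuation field
\[
\mathcal E^N_t(\varphi)=\frac1{\sqrt N}\sum_j\varphi(j/N)\,\overline{e_j}\big(\ve^{2/3}N^{5/3}t\big),\qquad \varphi\in C^\infty(\R/\Z),
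\]
converges in the sense of finite-dimensional distributions to the solution of \eqref{eq:main} on $\R/\Z$ started from standard white noise, with $\kappa=c_*|a|^{-2/3}$.
\end{theorem}

\begin{remark}
Fourth moments are bounded, so the covariances converge as well. Hence the rescaled energy correlation converges weakly to the periodized $5/3$-stable density, with Fourier coefficients $e^{-\kappa|\theta|^{5/3}t}$. An amplitude determined by the exact KPZ two-point function was proposed in \cite{vB}. The mode-coupling formula of \cite{Sp} has $\int f_{\mathrm{KPZ}}^2\approx0.390$ where ours has $\frac89\mk\approx0.454$.
\end{remark}

\begin{remark}
The proof gives no rate of growth for $K_N$. The case $\ve=N^{-b}$ with $0\le b<1/4$, which includes a fixed anharmonicity, is not covered. Neither is the deterministic chain.
\end{remark}

\section{Martingale Decomposition}\label{sec:mart}

Until Section~\ref{sec:limit} we work under the hypotheses of Theorem~\ref{thm:cross} with a single wave number $k$. We write $\theta_n=n^2k\to\theta>0$ and $G_n=a\ve\sqrt n/(2\sqrt2)\to G$. Note that $\ve=O(n^{-1/2})$.

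\subsection{The corrector}
Let $I_m(f)$ be the Wick polynomial of a standard white noise $\phi$ with symmetric kernel $f$. If $f$ is a Schwartz function, $I_m(f)$ is an ordinary polynomial function of $\phi$, and it can be evaluated at any tempered distribution. Let $\cC$ be the space of finite sums $F=\sum_{m\ge1}I_m(f_m)$ with complex $\hat f_m\in C_c^\infty(\R^m)$. Let $\cC_0$ be the subspace on which $\hat f_m(0)=0$ for all $m$.

A polynomial $F$ is \emph{cylindrical} if it is a polynomial in finitely many $\phi(\varphi_\alpha)$ with $\varphi_\alpha\in\cZ$. Its partial derivatives are then denoted by $F_\alpha,F_{\alpha\beta},\dots$. Translations act by $\mathsf T_x\phi(\varphi)=\phi(\varphi(\cdot-x))$. Their generator is the derivation $\partial$ with $\partial\phi(\varphi)=-\phi(\varphi')$. We also write $\sD_xF=\partial_x\frac{\delta F}{\delta\phi(x)}$, which equals $\sum_\alpha F_\alpha\varphi_\alpha'(x)$ for cylindrical $F$.

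Fix a real even $\rho\in\cZ$ with $\hat\rho=1$ on $[-1,1]$, and put $\rho_\delta=\delta^{-1}\rho(\cdot/\delta)$. Define
\[
\langle q;\phi,\tilde\phi\rangle_\delta=\iint q(x)\rho_\delta(x-y)\phi(x)\tilde\phi(y)\,dx\,dy,\qquad
J_\delta=\langle\rho;\phi,\phi\rangle_\delta-\rho_\delta(0).
\]
The regularized generator of \eqref{eq:SBE} is $\cL_0+G\cB^\delta$, where
\[
\cL_0F=D\sum_\alpha F_\alpha\phi(\varphi_\alpha'')+D\sum_{\alpha,\beta}F_{\alpha\beta}\int\varphi_\alpha'\varphi_\beta',\qquad
\cB^\delta F=\sum_\alpha F_\alpha\langle\varphi_\alpha';\phi,\phi\rangle_\delta .
\]
The operator $\cL_0$ multiplies $\hat f_m$ by $-D|\xi|^2$. For small $\delta$, convolution with $\rho_\delta$ leaves $\varphi_\beta$ and $\varphi_\alpha'\varphi_\beta$ unchanged. The product formula then gives, with $\diamond$ the Wick product,
\[
\cB^\delta F=\sum_\alpha F_\alpha\diamond\langle\varphi_\alpha';\phi,\phi\rangle_\delta+\sum_{\alpha,\beta}F_{\alpha\beta}\diamond\phi\big((\varphi_\alpha\varphi_\beta)'\big)=:\cB_+^\delta F+\cB_-F .
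\]
The double contraction is the integral of a derivative and vanishes. On a kernel $f$ of degree $m$,
\begin{equation}\label{eq:Bpm}
\begin{aligned}
\widehat{\cB^\delta_+f}(\xi_0,\dots,\xi_m)&=m\Sym\big[\ii(\xi_0+\xi_1)\hat\rho(\delta\xi_0)\hat f(\xi_0+\xi_1,\xi_2,\dots,\xi_m)\big],\\
\widehat{\cB_-f}(\xi_1,\dots,\xi_{m-1})&=m(m-1)\Sym\Big[\ii\xi_1\int\hat f(u,\xi_1-u,\xi_2,\dots,\xi_{m-1})\frac{du}{2\pi}\Big].
\end{aligned}
\end{equation}
Thus $\cL_0F$ and $\cB^\delta F$ belong to $\cC_0$. Let $\cB_+$ be given by \eqref{eq:Bpm} with $\delta=0$, and put $\cB=\cB_++\cB_-$ and $\cL=\cL_0+G\cB$.

All polynomials will be summed over translations. Hence only the restrictions of their kernels to $\Sigma_m=\{\xi_1+\dots+\xi_m=0\}$ will matter. Equip $\Sigma_m$ with the measure $\prod_{l<m}d\xi_l/2\pi$ and set
\[
(F,\tilde F)=\sum_{m\ge2}m!\int_{\Sigma_m}\hat f_m\,\hat{\tilde f}_m^{\,*},\qquad
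|F|_r^2=\sum_{m\ge2}m!\int_{\Sigma_m}(D|\xi|^2)^r|\hat f_m|^2\quad(r=0,\pm1).
\]
Let $J$ be the element of degree two with Fourier kernel $1$ on $\Sigma_2$. By dominated convergence,
\begin{equation}\label{eq:delta0}
|J_\delta-J|_{-1}\to0,\qquad|\cB^\delta F-\cB F|_{-1}\to0\qquad(\delta\to0).
\end{equation}
By \eqref{eq:Bpm}, $\cB$ is antisymmetric for $(\cdot,\cdot)$. For a family $Y_x=\sum_mI_{m-1}(y_m(x;\cdot))$ with Schwartz kernels $y_m$, put $Y^\sharp=\int\mathsf T_{-x}Y_x\,dx$. If only $m\geq2$ occurs, Plancherel's formula gives
\begin{equation}\label{eq:sharp}
E|Y^\sharp|^2=\sum_m(m-1)!\int_{\Sigma_m}|\hat y_m|^2,\qquad\text{and in particular}\quad D\,E|(\sD F)^\sharp|^2=|F|_1^2 .
\end{equation}

\begin{definition}
An \emph{$\eta$-corrector} is a cylindrical $F\in\cC$ without a component of degree one, such that $F-J_\delta\in\cC_0$ (a condition independent of $\delta$) and
\begin{equation}\label{eq:corr}
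|\ii\theta(F-J)-\cL F|_{-1}\le\eta .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:corr}
For all $G\in\R$, $\theta\ne0$ and $\eta>0$ there is an $\eta$-corrector. Every $\eta$-corrector satisfies $\big||F|_1-\sqrt{2\Lambda_G(\theta)}\big|\le\eta$.
\end{proposition}

The proof is in Appendix~\ref{app:corr}.

\subsection{Observables and sound modes}
An \emph{observable} is a sequence, indexed by $n$, of complex polynomials of bounded degree in the $r_j$ and $p_j$. Put
\[
[X]=N^{-1/2}\sum_{j\in\Z/N\Z}e^{-\ii kj}\tau_jX .
\]
Then $[1]=0$, $[\tau_jX]=e^{\ii kj}[X]$ and $[e_0]=\hat e(k)$.

We write $X=O(n^b)$ if $X=\sum_{l\ge1}X^{(l)}$, where the $X^{(l)}$ have bounded degree, depend only on the sites $|j|\le ln$, and satisfy $\|X^{(l)}\|\le C_pl^{-p}n^b$. For a family indexed by $j$, the notation $X_j=O(n^b)$ includes decay in $j$: it means that $(1+|j|/n)^pX_j=O(n^b)$ uniformly in $j$, for each $p$. On polynomials of bounded degree in our independent variables all $L^p$-norms with $2\le p<\infty$ are equivalent, uniformly in $n$. Hence these orders multiply. By independence,
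\begin{equation}\label{eq:bracket}
X=O(n^b)\quad\Longrightarrow\quad\|[X]\|\le Cn^{b+1/2}.
\end{equation}

An observable is \emph{local} if it has bounded coefficients and depends on a fixed finite set of sites. Let $x,y$ be local and centered, and let $x_j=\tau_jx$, $y_j=\tau_jy$. If the numbers $c_j$ and $c_{jl}$ are bounded and decay faster than any power of $|j|/n$ and $|l|/n$, then
\begin{equation}\label{eq:static}
\sum_jc_jx_j=O(n^{1/2}),\qquad\sum_{j,l}c_{jl}x_jy_l=O(n).
\end{equation}
In the second sum, the terms with overlapping factors are bounded one by one, and the variance of the remaining sum is computed by independence. Since $N\ge cn^2$, such a sum changes by less than any power of $n^{-1}$ when it is taken over $\Z$ instead of $(-N/2,N/2]$. We ignore errors of this kind.

Let $z_j=\overline{r_j}+a\ve\,\overline{e_j}$. Define random distributions
\[
R(\varphi)=\frac1{\sqrt n}\sum_j\varphi\Big(\frac{j-1/2}n\Big)z_j,\qquad
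P(\varphi)=\frac1{\sqrt n}\sum_j\varphi\Big(\frac jn\Big)p_j,\qquad
\Phi^\sigma=\frac{R-\sigma P}{\sqrt2}\quad(\sigma=\pm).
\]
A \emph{smooth polynomial} is a polynomial in $(\Phi^+,\Phi^-)$ with Schwartz kernels independent of $n$. Every Schwartz kernel is a rapidly convergent sum of tensor products, and our bounds depend on finitely many Schwartz seminorms. So by \eqref{eq:static} a smooth polynomial is $O(1)$. By the central limit theorem it converges, with all its moments, to the same polynomial of two independent white noises. For a smooth polynomial $\psi$ of $\Phi^\sigma$, Taylor's formula gives
\begin{equation}\label{eq:grad}
\nabla_j\psi=-\frac{\sigma}{\sqrt2}\,n^{-3/2}d_j\,\sD_{j/n}\psi+O(n^{-2}).
\end{equation}

The following seminorm measures errors on the time scale $n^3$.

\begin{definition}\label{def:n}
Let $\nn(X)\in[0,\infty]$ be the infimum of $\limsup_n\|\Theta\|$ over all decompositions
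\[
[X]=n^2A[W]+[B]+n^{3/2}[\Theta]
\]
in which $W=O(n^{-1})$, $\nabla_jW=O(n^{-2})$, $B=O(n^{-1/2})$, and the observable $\Theta$ is odd at $0$. We call $X$ \emph{negligible} if $\nn(X)=0$.
\end{definition}

If $\nn(X)<\infty$ and $c_n$ is bounded, then $\nn(c_nX)\le\nn(X)\limsup|c_n|$. If each $\Theta_j$ is odd at $j$, then
\begin{equation}\label{eq:odd}
\nn\Big(\sum_j\Theta_j\Big)\le\limsup_n n^{-3/2}\Big\|\sum_je^{\ii kj}\tau_{-j}\Theta_j\Big\|\le\limsup_nn^{-3/2}\sum_j\|\Theta_j\| .
\end{equation}

The term $[B]$ is bounded in $L^2$ but need not be small. Its projection on the energy produces the drift of the limiting process, as the next statement shows.

\begin{proposition}\label{prop:time}
If $\nn(X)<\infty$, then $b_n=\langle[X],[e_0]\rangle$ is bounded and
\[
\limsup_n\tn{[X]-b_n[e_0]}\le C(T,\gamma)\,\nn(X).
\]
\end{proposition}

\begin{proposition}\label{prop:transfer}
Let $\sigma=\pm$, let $F\in\cC$ be cylindrical, and let $E\in\cC_0$. For all small $\delta$,
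\begin{gather}
\nn\big(E(\Phi^\sigma)\big)\le C(\gamma)|E|_{-1},\label{eq:t1}\\
\nn\Big(n^2L\,F(\Phi^\sigma)+\big(\ii\sigma\theta_nF-\cL_0F-\sigma G\cB^\delta F\big)(\Phi^\sigma)\Big)\le C(F)\sqrt\delta,\label{eq:t2}\\
\nn\Big(np_0v_1+\tfrac12J_\delta(\Phi^+)-\tfrac12J_\delta(\Phi^-)\Big)\le C\sqrt\delta .\label{eq:t3}
\end{gather}
\end{proposition}

It is essential that the constant in \eqref{eq:t1} does not depend on the degree of $E$. Proposition~\ref{prop:transfer} is proved in Sections~\ref{sec:bg} and~\ref{sec:RL}, and Proposition~\ref{prop:time} in Section~\ref{sec:equi}.

\subsection{The corrected energy}
Let $\eta\le1$ and let $F$ be an $\eta$-corrector. Put $F^+=F$, and let $F^-$ have the Fourier kernels $\hat f_m^{\,*}$. Conjugating the Fourier kernels changes the sign of $\cB$, so
\begin{equation}\label{eq:corrs}
|\ii\sigma\theta(F^\sigma-J)-\cL_0F^\sigma-\sigma G\cB F^\sigma|_{-1}\le\eta\qquad(\sigma=\pm).
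\end{equation}
Define the corrected energy and its Dynkin martingale by
\begin{equation}\label{eq:H}
H=\Big[e_0-\frac1{2n}\sum_\sigma F^\sigma(\Phi^\sigma)\Big],\qquad
M_t=H(n^3t)-H(0)-\int_0^t(n^3LH)(n^3u)\,du .
\end{equation}

\begin{lemma}\label{lem:mart}
We have
\[
\hat e(k,n^3t)=\hat e(k,0)-\Lambda_G(\theta)\int_0^t\hat e(k,n^3u)\,du+M_t+\mathcal R_t,\qquad
\limsup_n\sup_{t\le T}\|\mathcal R_t\|\le C\eta,
\]
where $C$ depends neither on $\eta$ nor on $F$.
\end{lemma}

\begin{proof}
By \eqref{eq:bracket}, $\|H-[e_0]\|\to0$. By \eqref{eq:current},
\begin{equation}\label{eq:Le}
n^3A[e_0]=\ii\theta_n[np_0v_1]+[O(n^{-1})],\qquad n^3S[e_0]=[O(n^{-1})].
\end{equation}
Thus $n^3LH=[X]$ with $X=\ii\theta_nnp_0v_1-\frac12\sum_\sigma n^2LF^\sigma(\Phi^\sigma)+O(n^{-1})$. By \eqref{eq:t2} and \eqref{eq:t3}, $X$ differs from
\[
\frac12\sum_\sigma\Big(\ii\sigma\theta_n(F^\sigma-J_\delta)-\cL_0F^\sigma-\sigma G\cB^\delta F^\sigma\Big)(\Phi^\sigma)
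\]
by at most $C(F)\sqrt\delta$ in the seminorm $\nn$. Since $F^\sigma-J_\delta\in\cC_0$, \eqref{eq:t1} allows us to replace $\theta_n$ by $\theta$. Apply \eqref{eq:t1} to the resulting expression and let $\delta\to0$. By \eqref{eq:delta0} and \eqref{eq:corrs} we get $\nn(X)\le C\eta$.

By Proposition~\ref{prop:time} it remains to compute $b_n=\langle H,n^3(S-A)[e_0]\rangle$. Since $[e_0]$ is orthogonal to $[p_0v_1]$, \eqref{eq:Le} gives
\[
b_n=-\frac{\ii\theta_n}2\sum_\sigma\big\langle[F^\sigma(\Phi^\sigma)],[p_0v_1]\big\rangle+o(1).
\]
Integration by parts gives
\[
\big\langle[F^\sigma(\Phi^\sigma)],[p_0v_1]\big\rangle=\sum_je^{\ii kj}E\big[\partial_{p_j}\partial_{r_{j+1}}F^\sigma(\Phi^\sigma)\big]\longrightarrow-\sigma\int f_2^\sigma(x,x)\,dx=-\frac\sigma2(F^\sigma,J).
\]
Hence $b_n\to\frac12\re\big(\ii\theta(F,J)\big)$. Pairing \eqref{eq:corr} with $F$ and using the antisymmetry of $\cB$, we find
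\[
\big|\re\big(\ii\theta(F,J)\big)+|F|_1^2\big|\le\eta|F|_1 .
\]
By Proposition~\ref{prop:corr}, $|\lim b_n+\Lambda_G(\theta)|\le C\eta$.
\end{proof}

\section{The Second-Order Boltzmann--Gibbs Principle}\label{sec:bg}

We begin with the evolution of the sound modes. Expanding $V_\ve$ and using $E[r_0]=O(\ve)$, we obtain
\[
v_j-z_j=\frac{a\ve}2\big(\overline{r_j}\,v_j-p_j^2\big)+\ve^2\big(b_1\overline{(r_j^3-3r_j)}+b_2z_j\big)+\ve^3x_j,
\]
where $b_1,b_2$ are bounded numbers and $x$ is local and centered. Also $Az_j$ is the discrete gradient of $p_j+a\ve p_jv_{j+1}$. We sum by parts. Because of the half-step in the definition of $R$, the difference quotients are centered and approximate $\varphi'$ to order $n^{-2}$. The result is
\begin{equation}\label{eq:mode}
\begin{aligned}
n^2A\Phi^\sigma(\varphi)={}&\sigma n\Phi^\sigma(\varphi')+G_n\sum_j\varphi'(\tfrac jn)\big(-2p_jv_{j+1}+\sigma(\overline{r_j}\,v_j-p_j^2)\big)\\
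&+b_1'n^{-1/2}\sum_j\varphi'(\tfrac jn)\overline{(r_j^3-3r_j)}+b_2'R(\varphi')+O(n^{-1/2}),
\end{aligned}
\end{equation}
with bounded $b_1',b_2'$. Let $\partial^\sigma$ be the derivation $\partial$ acting on $\Phi^\sigma$ only. For every smooth polynomial $\psi$, \eqref{eq:mode} and \eqref{eq:static} imply
\begin{equation}\label{eq:transport}
n^2A\psi=-n(\partial^+-\partial^-)\psi+O(n^{1/2}).
\end{equation}

We must replace the nonlinear terms of \eqref{eq:mode} in the presence of a polynomial factor. In this section $\psi$ is a cylindrical polynomial of $\Phi^\sigma$, possibly constant, $q\in\cZ$ and $q_j=q(j/n)$. Constants denoted by $C$ may depend on $\psi$ and $q$ but not on $\delta$. Those implicit in $O(\cdot)$ may also depend on $\delta$.

\begin{proposition}\label{prop:bg}
For all small $\delta$,
\begin{gather}
\nn\Big(\psi\Big\{\sum_jq_jp_jv_{j+1}-\langle q;R,P\rangle_\delta\Big\}\Big)\le C\sqrt\delta,\label{eq:bg1}\\
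\nn\Big(\psi\Big\{\sum_jq_j(\overline{r_j}\,v_j-p_j^2)-\langle q;R,R\rangle_\delta+\langle q;P,P\rangle_\delta\Big\}\Big)\le C\sqrt\delta,\label{eq:bg2}\\
\nn\Big(\psi\,n^{-1/2}\sum_jq_j\overline{(r_j^3-3r_j)}\Big)=0.\label{eq:bg3}
\end{gather}
\end{proposition}

We will use the identity
\begin{equation}\label{eq:prod}
\psi\,\Theta_l=\big(\psi+\tfrac12\nabla_l\psi\big)\Theta_l-\tfrac12\Theta_l\nabla_l\psi .
\end{equation}
If $\Theta_l$ is odd at $l$, so is the first term on the right.

Call a sequence $(c_l)$ a \emph{$\delta$-kernel} if $|c_l|\le C_p(1+|l|/(\delta n))^{-p}$ and its Fourier series vanishes on $[-1/(\delta n),1/(\delta n)]$. Convolution with it annihilates $\varphi(\cdot/n)$ if $\hat\varphi$ is supported in $[-1/\delta,1/\delta]$. Put
\[
w_l=n^{-1}\rho_\delta(l/n),\qquad\chi_l=\sum_{m\le l}(\mathbf 1_{m=0}-w_m),\qquad\tilde\chi_l=n^{-1}\sum_{m\le l}\chi_m .
\]
By Poisson summation, for large $n$ the Fourier series of $w$ equals $1$ on that interval. Hence $\chi$ and $\tilde\chi$ are $\delta$-kernels. Moreover, for any sequence $x$,
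\begin{equation}\label{eq:chi}
x_j-(w*x)_j=\sum_l\chi_{l-j}(x_l-x_{l+1}),\qquad\chi_0=-\chi_{-1}=\tfrac12(1-w_0).
\end{equation}

\begin{lemma}\label{lem:exchange}
Let $c$ be a $\delta$-kernel, let $x_j$ be one of $v_{j+1}$, $\overline{r_j}$, $p_j$, and let $q_{jl}$ be either $q_j$ or $q_{l+1}$. Put
\[
Z=\sum_{j,l}q_{jl}\,c_{l-j}\,d_l\,x_j,
\]
where the terms with $j\in\{l,l+1\}$ are omitted if $x_j=p_j$. Then $\nn(\psi Z)\le C\sqrt\delta$ for small $\delta$.
\end{lemma}

\begin{proof}
Write $Z=\sum_ld_lY_l$. Then $d_lY_l$ is odd at $l$, $Y_l=O(n^{1/2})$, and $\sum_l\|Y_l\|\le C\sqrt\delta\,n^{3/2}$. By \eqref{eq:odd}, the first terms of \eqref{eq:prod} contribute at most $C\sqrt\delta$. By \eqref{eq:grad}, the second terms add up to
\[
\frac{\sigma}{2\sqrt2}\sum_\alpha\psi_\alpha\,n^{-3/2}\sum_{j,l}\varphi_\alpha'(\tfrac ln)\,q_{jl}\,c_{l-j}\,d_l^2\,x_j+O(n^{-1/2}).
\]
By \eqref{eq:static}, replacing $d_l^2$ by its mean and restoring the omitted terms costs $O(n^{-1/2})$. The sum over $l$ is then zero for small $\delta$, because $\varphi_\alpha'$ and $q$ have compactly supported Fourier transforms.
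\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bg}]
The differences $v_j-z_j$ and $\overline{r_j}-z_j$ are centered and have coefficients $O(\ve)$. Hence
\[
\sum_jq_jv_{j+1}(w*p)_j=\langle q;R,P\rangle_\delta+O(n^{-1/2}),\qquad\sum_jq_j\overline{r_j}(w*v)_j=\langle q;R,R\rangle_\delta+O(n^{-1/2}),
\]
while $\sum_jq_jp_j(w*p)_j=\langle q;P,P\rangle_\delta$. So \eqref{eq:bg1} follows from \eqref{eq:chi} and Lemma~\ref{lem:exchange}.

For \eqref{eq:bg2}, let $W=n^{-2}\sum_{j,l}q_j\chi_{l-j}\overline{r_j}\,p_l$ and
\[
Z_1=\sum_jq_jp_j\sum_{l\ne j-1,j}\chi_{l-j}d_l,\qquad Z_2=-\sum_jq_jd_{j-1}\sum_{l\ne j-1,j}\chi_{l-j}p_l .
\]
Both $Z_1$ and $Z_2$ are covered by Lemma~\ref{lem:exchange}, the second with a reflected kernel. By \eqref{eq:chi},
\begin{align*}
n^2AW&=-\sum_jq_j\overline{r_j}\big(v_j-(w*v)_j\big)+Z_2+\chi_0\sum_jq_j(p_j-p_{j-1})^2,\\
Z_1&=\sum_jq_jp_j\big(p_j-(w*p)_j\big)-\chi_0\sum_jq_j\big(2p_j^2-p_jp_{j+1}-p_jp_{j-1}\big).
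\end{align*}
The two sums containing $\chi_0$ add up to $\chi_0\sum_j(q_{j+1}-q_j)\overline{p_jd_j}=O(n^{-1/2})$. Therefore the expression in braces in \eqref{eq:bg2} equals $Z_2-Z_1-n^2AW+O(n^{-1/2})$.

By \eqref{eq:static}, $W=O(n^{-1})$. Since $\chi_l-\chi_{l-1}=\mathbf 1_{l=0}-w_l$, we also have $\nabla_jW=O(n^{-2})$. The same bounds hold for $\psi W$. By \eqref{eq:transport},
\[
\psi\,n^2AW=n^2A(\psi W)+\sigma(\partial^\sigma\psi)\,nW+O(n^{-1/2}).
\]
The first term is negligible by definition. Lemma~\ref{lem:exchange} applies to the second, because $nW=\sum_{j,l}q_j\tilde\chi_{l-j}d_l\,\overline{r_j}$. This proves \eqref{eq:bg2}.

For \eqref{eq:bg3}, note first the following consequence of \eqref{eq:prod}, \eqref{eq:grad} and \eqref{eq:odd}:
\begin{equation}\label{eq:small}
\text{if $\Theta_l=O(1)$ is odd at $l$, then $\psi\sum_l\Theta_l$ is negligible.}
\end{equation}
Let $y_j=\overline{r_j^2}$ and $\pi_j=\sum_{l=0}^{n-1}(1-l/n)p_{j+l}$. Then $A\pi_j=-v_j+n^{-1}\sum_{l=1}^nv_{j+l}$, and so
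\begin{equation}\label{eq:cubic}
y_jv_j-2r_j=-A(y_j\pi_j)+\frac{y_j}n\sum_{l=1}^nv_{j+l}-2r_jd_{j-1}(\pi_j-p_j)+2r_j(p_j^2-1)-2r_jp_{j-1}p_j .
\end{equation}
Multiply by $\psi n^{-1/2}q_j$ and sum over $j$. A centered local term with coefficients $O(\ve)$ then contributes $O(n^{-1/2})$. Hence we may replace the left side by $\overline{(r_j^3-3r_j)}$, and $r_j$ by $\overline{r_j}$ in the fourth term on the right.

The first term on the right gives $-\psi\,n^2AW'$, where $W'=n^{-5/2}\sum_jq_jy_j\pi_j$ satisfies $W'=O(n^{-3/2})$ and $\nabla_jW'=O(n^{-5/2})$. It is negligible because $W'n^2A\psi=O(n^{-1/2})$. The second term gives $O(n^{-1/2})$ by \eqref{eq:static}. The third is covered by \eqref{eq:small}.

The last two terms have the form $x_jh(p_j)$, where $x_j$ and $h(p_j)$ are centered and $x_j$ does not depend on $p_l$ for $l\ge j$. Write
\[
h(p_j)=\frac1n\sum_{l=1}^nh(p_{j+l})+\sum_{l=0}^{n-1}\Big(1-\frac ln\Big)\big(h(p_{j+l})-h(p_{j+l+1})\big).
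\]
The first sum contributes $O(n^{-1/2})$ by \eqref{eq:static}. In the second, collect the terms with the same value of $j+l$. By \eqref{eq:static} they form a family as in \eqref{eq:small}.
\end{proof}

\section{Riemann--Lebesgue Estimates}\label{sec:RL}

The two sound modes travel in opposite directions. The next lemma turns this fact into an estimate that holds on the time scale $n^3$.

\begin{lemma}\label{lem:RL}
If $\psi$ is a smooth polynomial, then $\partial^+\psi$ and $\partial^-\psi$ are negligible. Moreover, with $\partial=\partial^++\partial^-$,
\begin{equation}\label{eq:shift}
[n\partial\psi]=\ii\theta_n[\psi]+[O(n^{-1})].
\end{equation}
\end{lemma}

\begin{proof}
Taylor's formula gives $n\partial\psi=\frac12n^2(\tau_1-\tau_{-1})\psi+O(n^{-1})$. This implies \eqref{eq:shift}, and hence $\partial\psi$ is negligible. Taking $W=-\psi/n$ in Definition~\ref{def:n} and using \eqref{eq:transport}, we see that $(\partial^+-\partial^-)\psi$ is negligible too.
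\end{proof}

We will often use the following special case. Suppose a smooth polynomial is linear in $\Phi^{-\sigma}$, and its kernels have zero integral in the variable attached to $\Phi^{-\sigma}$. Then it lies in the range of $\partial^{-\sigma}$, so it is negligible.

\begin{proof}[Proof of \eqref{eq:t1}]
The component of degree one has the form $\Phi^\sigma(\varphi')$ and is negligible, so we discard it. Let $f_m$, $m\ge2$, be the other kernels of $E$. Let $\omega$ be a smooth radial cutoff with values in $[0,1]$, equal to one near the origin, and set
\[
\hat y_m(\xi)=\ii m\Big((1-\omega(\xi))\frac{\xi_1\hat f_m(\xi)}{|\xi|^2}+\omega(\xi)\int_0^1(\partial_1\hat f_m)(t\xi)\,dt\Big).
\]
Since $\hat f_m(0)=0$, we have $f_m=-\Sym\partial_1y_m$. With $Y_x=\sum_mI_{m-1}(y_m(x;\cdot))$, the product formula and an integration by parts give
\[
E(\phi)=-\phi(\partial_xY)-\int\sD_xY_x\,dx .
\]
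Here $\phi(\partial_xY)=\int\phi(x)\partial_xY_x\,dx$, and $\sD_xY_x$ means $\sD_{x'}Y_x$ at $x'=x$.

Evaluate $Y$ at $\Phi^\sigma$ and let $\Theta_j=n^{1/2}d_j\big(Y_{j/n}+\frac12\nabla_jY_{j/n}\big)$, which is odd at $j$. Summation by parts, \eqref{eq:grad} and \eqref{eq:static} give
\[
\sum_j\Theta_j=P(\partial_xY)-\frac\sigma{\sqrt2}\int\sD_xY_x\,dx+O(n^{-1/2})
=\frac\sigma{\sqrt2}\Big(E(\Phi^\sigma)+\Phi^{-\sigma}(\partial_xY)\Big)+O(n^{-1/2}).
\]
The term containing $\Phi^{-\sigma}$ is negligible. Furthermore $n^{-3/2}\sum_je^{\ii kj}\tau_{-j}\Theta_j=d_0Y^\sharp+O(n^{-1})$, and $d_0$ is asymptotically independent of $\Phi^\sigma$. By \eqref{eq:odd},
\[
\nn\big(E(\Phi^\sigma)\big)\le2\|Y^\sharp(\phi)\| .
\]
By \eqref{eq:sharp}, the right side tends to $2\sqrt D\,|E|_{-1}$ as the support of $\omega$ shrinks to the origin.
\end{proof}

\begin{proof}[Proof of \eqref{eq:t2}]
We have $n^2S\Phi^\sigma(\varphi)=D(\Phi^\sigma-\Phi^{-\sigma})(\varphi'')+O(n^{-1/2})$. A second-order Taylor expansion, with \eqref{eq:grad} and \eqref{eq:static}, then gives
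\[
n^2SF(\Phi^\sigma)=(\cL_0F)(\Phi^\sigma)-D\sum_\alpha F_\alpha\Phi^{-\sigma}(\varphi_\alpha'')+O(n^{-1/2}).
\]
The sum is negligible by Lemma~\ref{lem:RL}.

Next insert \eqref{eq:mode} in $n^2AF=\sum_\alpha F_\alpha\,n^2A\Phi^\sigma(\varphi_\alpha)$. The first term gives $-\sigma n\partial F$, which \eqref{eq:shift} replaces by $-\ii\sigma\theta_nF$. The cubic term is negligible by \eqref{eq:bg3}. The term containing $R$ is a bounded multiple of $-\partial^\sigma F+\sum_\alpha F_\alpha\Phi^{-\sigma}(\varphi_\alpha')$, so it is negligible. By \eqref{eq:bg1} and \eqref{eq:bg2}, the quadratic terms may be replaced, with an error $C(F)\sqrt\delta$, by
\[
\sigma G_n\sum_\alpha F_\alpha\Big(\langle\varphi_\alpha';\Phi^\sigma,\Phi^\sigma\rangle_\delta-\langle\varphi_\alpha';\Phi^{-\sigma},\Phi^{-\sigma}\rangle_\delta+2\langle\varphi_\alpha';\Phi^{-\sigma},\Phi^\sigma\rangle_\delta\Big).
\]
The first of these three terms is $\sigma G_n\cB^\delta F$, and \eqref{eq:t1} allows us to replace $G_n$ by $G$. The second lies in the range of $\partial^{-\sigma}$. For the third, observe that
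\[
\varphi_\alpha'(x)\rho_\delta(x-y)-\rho(x)\varphi_\alpha'(y)
\]
has zero integral in $x$ when $\delta$ is small. Up to a negligible error, the third term is therefore a multiple of
\[
\Phi^{-\sigma}(\rho)\sum_\alpha F_\alpha\Phi^\sigma(\varphi_\alpha')=-\partial^\sigma\big(\Phi^{-\sigma}(\rho)F\big),
\]
which is negligible.
\end{proof}

\begin{proof}[Proof of \eqref{eq:t3}]
For large $n$, Poisson summation gives $\sum_j\rho(j/n)e^{\ii kj}=n$. Hence $[np_0v_1]=[\sum_j\rho(j/n)p_jv_{j+1}]$. By \eqref{eq:bg1} with $\psi=1$, this sum may be replaced by
\[
\langle\rho;R,P\rangle_\delta=-\tfrac12J_\delta(\Phi^+)+\tfrac12J_\delta(\Phi^-)-\tfrac12\iint\big(\rho(x)-\rho(y)\big)\rho_\delta(x-y)\Phi^-(x)\Phi^+(y)\,dx\,dy .
\]
For small $\delta$ the last kernel has zero integral in $x$, so the last term is negligible.
\end{proof}

\section{Equipartition of Energy}\label{sec:equi}

Call a sequence $Z$ \emph{null} if $\tn Z\to0$ and $\langle Z,[e_0]\rangle\to0$. By \eqref{eq:KV} and \eqref{eq:Le},
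\begin{equation}\label{eq:null}
AU\text{ is null if }\|U\|=o(n^2)\text{ and }\|U\|_1=o(n^{3/2}).
\end{equation}
We will also use two elementary bounds, valid for any $W$ and for $\Theta$ odd at some site:
\begin{equation}\label{eq:elem}
\|[W]\|_1\le C\sum_j\|\nabla_jW\|,\qquad\|[\Theta]\|_{-1}\le C\|\Theta\| .
\end{equation}
The first is the triangle inequality. The second follows from $\langle\Theta,f\rangle=-\frac12\langle\Theta,\nabla_jf\rangle$ for $\Theta$ odd at $j$.

\begin{lemma}\label{lem:equi}
If $B=O(n^{-1/2})$, then $[B]-\langle[B],[e_0]\rangle[e_0]$ is null.
\end{lemma}

\begin{proof}
By \eqref{eq:bracket} and the first bound in \eqref{eq:KV}, we may assume that $B$ depends on an interval of length at most $\ell$, where $\ell$ is a fixed multiple of $n$. From now on we use only this property and the bound $\|[B]\|\le C$. We will prove that
\begin{equation}\label{eq:claim}
[B]-c_n[p_0^2-1]\quad\text{is null for some bounded sequence }c_n .
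\end{equation}
This suffices. Indeed, \eqref{eq:claim} then holds for $e_0$ as well, and pairing with $[e_0]$ gives $c_n=\langle[B],[e_0]\rangle+o(1)$ for $B$ and $c_n\to1$ for $e_0$.

Let $h_m$ be the orthonormal polynomials of $r_0$ and $H_m$ those of $p_0$. The coefficients of $h_m-H_m$ are $O(\ve)$. A \emph{monomial} is a nonconstant product of factors $h_m(r_j)$ and $H_m(p_j)$ in distinct variables. Monomials of diameter $O(n)$ that are not translates of each other have orthonormal images under $[\,\cdot\,]$. So we may expand $[B]$ in monomials and treat separately the four classes below, each of which has bounded norm.

In what follows, $Y$ has bounded degree and bounded norm, and depends on the sites $|j|\le\ell+1$. Note that $\sum_j\|\partial_{r_j}Y\|^2\le C$. If $g$ is a centered polynomial in one variable, within distance $O(n)$, on which $Y$ does not depend, then
\begin{equation}\label{eq:Yg}
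\|[Yg]\|\le C\|Y\|\,\|g\|,
\end{equation}
because each monomial occurs in $Yg$ with a bounded number of translates.

\emph{Step 1: at least two variables, one of them a momentum.}
This part is a finite sum of terms $[YH_m(p_0)]$, where $m\ge1$ and $Y$ is centered and independent of $p_0$. These terms are orthogonal to $[e_0]$. Fix an integer $K$ and let $d\in\{4\ell,8\ell,\dots,4K\ell\}$. The function $Y(H_m(p_0)-H_m(p_d))$ changes sign when $p_0$ and $p_d$ are transposed. This transposition is a product of $2d-1$ neighboring exchanges, so
\[
\|[Y(H_m(p_0)-H_m(p_d))]\|_{-1}\le Cd=o(n^{3/2}).
\]
The $K$ functions $[YH_m(p_d)]$ have bounded norm. They are orthogonal, since their monomials have different diameters. Averaging over $d$ and using \eqref{eq:KV}, we get $\limsup_n\tn{[YH_m(p_0)]}\le CK^{-1/2}$. Hence this part is null.

\emph{Step 2: at least two variables, all of them stretches, with a factor of degree one.}
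By \eqref{eq:Yg}, this part equals $[Yv_0]$ up to $O(\ve)$ in $L^2$, where $Y$ is a centered function of the $r_j$ with $j\ne0$. With $d$ as above and $\pi=p_0+\dots+p_{d-1}$,
\[
Y(v_d-v_0)=A(Y\pi)+\sum_j\pi\,d_{j-1}\,\partial_{r_j}Y .
\]
We have $\|[Y\pi]\|\le Cd$ and $\|[Y\pi]\|_1\le C$, so $A[Y\pi]$ is null. The $j$-th term of the sum vanishes for $j\in\{0,d\}$, and otherwise it is odd at $j-1$. By \eqref{eq:elem}, the image of the sum under $[\,\cdot\,]$ has $\|\cdot\|_{-1}$-norm at most $C\sqrt{d\ell}=o(n^{3/2})$. Averaging over $d$ as in Step 1 shows that $[Yv_0]$ is null.

\emph{Step 3: only stretches, with all factors of degree at least two.}
This part is a finite sum of terms $[Yh_m(r_0)]$, where $m\ge2$ and $Y$ is a possibly constant function of the $r_j$ with $j<0$. Write $h=h_{m-1}(r_0)$. Then
\[
Y(v_0h-h')=-A(Yhp_0)+Yhv_1+\big(h\,AY-Yh'p_{-1}\big)p_0+Yh'(p_0^2-1).
\]
The polynomial $v_0h-h'$ is centered and equals $\sqrt m\,h_m(r_0)$ up to coefficients $O(\ve)$. After applying $[\,\cdot\,]$, the first term on the right is null by \eqref{eq:null}, the second by Step 2, and the third by Step 1. Again by Step 1, the last one differs from $E[Yh']\,[p_0^2-1]$ by a null sequence.

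\emph{Step 4: the remaining monomials, $h_1(r_0)$ and $H_m(p_0)$.}
We may replace $h_1(r_0)$ by $v_0$. Now
\[
[p_0]=(1-e^{-\ii k})^{-1}A[r_0],\qquad[v_0]=(e^{\ii k}-1)^{-1}A[p_0].
\]
Since $\|[r_0]\|_1=0$ and $\|[p_0]\|_1\le Ck$, \eqref{eq:KV} gives $\tn{[p_0]}+\tn{[v_0]}\le C/n$. Both are orthogonal to $[e_0]$, so both are null. The case $m=2$ is the term retained in \eqref{eq:claim}. For $m\ge3$,
\[
\sqrt m\,H_m(p_0)=A\big(\overline{r_0}H_{m-1}(p_0)\big)+p_{-1}H_{m-1}(p_0)-\big(\overline{r_0}\,v_1-\overline{r_0}\,v_0+1\big)H_{m-1}'(p_0).
\]
The right side gives a null sequence by \eqref{eq:null} and Step 1. This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
Take a decomposition as in Definition~\ref{def:n}. By \eqref{eq:bracket} and \eqref{eq:elem}, $U=n^2[W]$ satisfies $\|U\|\le Cn^{3/2}$ and $\|U\|_1\le Cn$, so $AU$ is null. By \eqref{eq:KV} and \eqref{eq:elem}, $\tn{n^{3/2}[\Theta]}\le C(T,\gamma)\|\Theta\|$. The pairing of $n^{3/2}[\Theta]$ with $[e_0]$ tends to zero, because $\|[e_0]\|_1\le Ck$. Lemma~\ref{lem:equi} takes care of $[B]$.
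\end{proof}

\section{Identification of the Limit}\label{sec:limit}

\subsection{Proof of Theorem~\ref{thm:cross}}
Fix $\eta\le1$. For each wave number choose an $\eta$-corrector, and define $H$ and $M$ by \eqref{eq:H}. By \eqref{eq:grad},
\[
\nabla_jH=N^{-1/2}n^{-3/2}e^{-\ii kj}\tau_j\Delta,\qquad
\Delta=\frac{d_0}{2\sqrt2}\sum_\sigma\sigma(\sD F^\sigma)^\sharp(\Phi^\sigma)+O(n^{-1/2}).
\]
For two wave numbers $k,k'$, the predictable covariation of $M$ and $M'^*$ is the time integral of
\[
\frac{\gamma}{2N}\sum_je^{-\ii(k-k')j}\tau_j(\Delta\Delta'^*).
\]
This has variance $O(n/N)\to0$, and its mean is zero if $k\ne k'$. In the same way, the covariation of $M$ and $M'$ tends to zero, since $k+k'\notin2\pi\Z$. In the limit, the two terms of $\Delta$ are uncorrelated, because $F$ has no component of degree one. Hence \eqref{eq:sharp} gives $\frac\gamma2\|\Delta\|^2\to|F|_1^2$. Lindeberg's condition follows from
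\[
n^3\sum_jE|\nabla_jH|^4\le Cn^{-3}N^{-1}.
\]

By the martingale central limit theorem \cite[Chapter VIII]{JS}, the martingales converge jointly, as processes, to $|F_l|_1B_l$, $1\le l\le d$. Here $F_l$ is the corrector for $\theta_l$ and the $B_l$ are independent complex Brownian motions. Applying the theorem conditionally on the initial configuration shows that the $B_l$ are independent of the initial data. The variables $\hat e(k_l,0)$ converge to independent standard complex Gaussians.

Solving the linear equation of Lemma~\ref{lem:mart}, with $\Lambda=\Lambda_G(\theta)$, we get
\[
\hat e(k,n^3t)=e^{-\Lambda t}\hat e(k,0)+M_t-\Lambda\int_0^te^{-\Lambda(t-u)}M_u\,du+\mathcal R'_t,\qquad\limsup_n\sup_{t\le T}\|\mathcal R'_t\|\le C\eta .
\]
Let $n\to\infty$ and then $\eta\to0$. By Proposition~\ref{prop:corr}, $|F_l|_1^2\to2\Lambda_G(\theta_l)$, and the theorem follows. The argument also shows that the times may depend on $n$, provided they converge.\qed

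\subsection{Proof of Theorem~\ref{thm:53}}
Take $n=\lfloor\sqrt N\rfloor$ and $k_l=2\pi l/N$. Suppose first that $\ve N^{1/4}\to s\in(0,\infty)$, so that $\ve^{2/3}N^{5/3}\sim s^{2/3}n^3$. By Theorem~\ref{thm:cross}, the Fourier coefficients of $\mathcal E^N$ with $l\geq1$ converge to independent Ornstein--Uhlenbeck processes with rates
\[
s^{2/3}\Lambda_{as/(2\sqrt2)}(2\pi l).
\]
The coefficient with $l=0$ is constant in time, and in the limit it is a standard Gaussian independent of the others.

This holds along every convergent sequence of values of $\ve N^{1/4}$ and of times. So for each integer $K$ there is $N_K$ such that, for $N\ge N_K$ and $s=\ve N^{1/4}\in[1,K]$, the joint law of the coefficients with $|l|\le K$ at any $K$ times in $[0,K]$ is within Prokhorov distance $1/K$ of the Gaussian law above. Take $N_K$ strictly increasing and put $K_N=\max\{K:N_K\le N\}$.

The scaling of \eqref{eq:SBE} gives $m_{sG}(t)=s^{-4}m_G(s^4t)$, and hence
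\begin{equation}\label{eq:scaling}
\Lambda_{sG}(\theta)=s^6\Lambda_G(s^{-4}\theta).
\end{equation}
By Theorem~\ref{thm:symbol}, the rates above converge to $c_*|a|^{-2/3}(2\pi l)^{5/3}$ as $s\to\infty$. This proves the theorem for trigonometric polynomials $\varphi$. The general case follows from $\|\mathcal E_t^N(\varphi)\|\le C\sup|\varphi|$.\qed

\appendix

\section{Correctors for the Stochastic Burgers Equation}\label{app:corr}

We prove Proposition~\ref{prop:corr}, together with the continuity and positivity of $\Lambda$. Let $\mathcal H_r$ be the space of families $u=(u_m)_{m\ge2}$ of symmetric functions on $\Sigma_m$ with $|u|_r<\infty$.

\subsection{Existence}
\begin{lemma}\label{lem:sector}
If $f$ has degree $m$, then $|\cB_\pm f|_{-1}^2\le Cm^{3/2}|f|_0|f|_1$.
\end{lemma}

\begin{proof}
Let $g$ have degree $m+1$, and put $Tg(\xi)=\int\hat g(u,\xi_1-u,\xi_2,\dots,\xi_m)\frac{du}{2\pi}$. Then
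\[
(\cB_+f,g)=-(f,\cB_-g)=m\,(m+1)!\int_{\Sigma_m}\ii\xi_1\hat f\,(Tg)^* .
\]
The Cauchy--Schwarz inequality with suitable weights gives
\[
|Tg|^2\le C\Big(\int|\hat g|^2du\int u^2|\hat g|^2du\Big)^{1/2},\qquad
|\xi_1||Tg|^2\le C\int\big(u^2+(\xi_1-u)^2\big)|\hat g|^2du .
\]
By symmetry, $\int_{\Sigma_m}\xi_1^2|\hat f|^2=|f|_1^2/(D\,m\,m!)$, and likewise for $g$. The two inequalities therefore bound $|(\cB_+f,g)|$ by
\[
Cm^{3/4}|f|_1\big(|g|_0|g|_1\big)^{1/2}\qquad\text{and}\qquad Cm^{3/4}\big(|f|_0|f|_1\big)^{1/2}|g|_1,
\]
respectively. By duality these are the claims for $\cB_-$ and $\cB_+$.
\end{proof}

Let $J_\circ=I_2(\rho\otimes\rho)$ and $h=\ii\theta(J-J_\circ)+\cL J_\circ$. Then $h\in\mathcal H_{-1}$, and $h$ has degree at most three. For $F=J_\circ+u$ we have $\ii\theta(F-J)-\cL F=(\ii\theta-\cL)u-h$.

Let $\Pi$ be the projection on the degrees $2,\dots,K$. By Lemma~\ref{lem:sector} and the Lax--Milgram theorem, the equation
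\[
(K^{-1}+\ii\theta-\cL_0-G\,\Pi\cB\Pi)u=h
\]
has a solution $u=\Pi u\in\mathcal H_0\cap\mathcal H_1$. Put $x_m=m^{-1/2}|u_m|_0$ and $y_m=|u_m|_1$. Pairing with $u$ and taking the real part gives $\|y\|_{\ell^2}\le|h|_{-1}$. Pairing with $(u_m/m)_m$ and taking the imaginary part gives, by Lemma~\ref{lem:sector} and H\"older's inequality,
\[
|\theta|\,\|x\|_{\ell^2}^2\le|h|_{-1}\|y\|_{\ell^2}+C\sum_m(x_my_m)^{1/2}(y_{m-1}+y_{m+1})\le C\big(1+\|x\|_{\ell^2}^{1/2}\big).
\]
So $x$ and $y$ are bounded in $\ell^2$, uniformly in $K$. Taking weak limits in each degree, we obtain a family $u$ with $x,y\in\ell^2$ that solves $(\ii\theta-\cL)u=h$ degree by degree. The equation shows that $u_m\in\mathcal H_{-1}$ for each $m$. Lemma~\ref{lem:sector} gives
\begin{equation}\label{eq:tail}
\sum_mm^{-2}|\cB_\pm u_m|_{-1}^2\le C\sum_mx_my_m<\infty .
\end{equation}

Now let $c_m=\min\{1,(2-m/K)_+\}$ with $K\ge3$. Then
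\[
(\ii\theta-\cL)(c_mu_m)_m-h=G\sum_m\sum_\pm(c_{m\pm1}-c_m)\cB_\pm u_m .
\]
By \eqref{eq:tail}, this tends to zero in $\mathcal H_{-1}$ as $K\to\infty$. In bounded degree, $\ii\theta-\cL$ is continuous from $\mathcal H_1\cap\mathcal H_{-1}$ to $\mathcal H_{-1}$. Restrictions of finite sums of symmetrized tensor products of functions in $C_c^\infty(\R\setminus\{0\})$ are dense in $\mathcal H_1\cap\mathcal H_{-1}$. Approximating each $c_mu_m$ by such a sum and adding $J_\circ$, we obtain an $\eta$-corrector. It can be taken arbitrarily close in $\mathcal H_1$ to $F_\infty=J_\circ+u$.

If $F$ is an $\eta$-corrector and $F'$ is an $\eta'$-corrector, then
\[
|F-F'|_1^2=\re\big((\ii\theta-\cL)(F-F'),F-F'\big)\le(\eta+\eta')|F-F'|_1 .
\]
Hence $|F-F_\infty|_1\le\eta$ for every $\eta$-corrector. An $\eta$-corrector remains a $2\eta$-corrector for nearby values of $(G,\theta)$, so $|F_\infty|_1$ is continuous in these parameters. It is positive, because $F_\infty=0$ does not solve $\ii\theta(F_\infty-J)=\cL F_\infty$.

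It remains to prove that $|F_\infty|_1^2=2\Lambda_G(\theta)$. If $G=0$, then $F_\infty$ has degree two and kernel $\ii\theta/(\ii\theta+2D\xi_1^2)$. Thus
\[
\tfrac12|F_\infty|_1^2=\int\frac{2D\xi^2\,\theta^2}{\theta^2+4D^2\xi^4}\frac{d\xi}{2\pi}=\frac{|\theta|^{3/2}}{4\sqrt D}=\Lambda_0(\theta).
\]

\subsection{Relation with the two-point function}
Let $G\ne0$. We use the following facts from \cite[Sections 2 and 3]{GP18}. The Cole--Hopf solution of \eqref{eq:SBE} is the stationary energy solution. In particular,
\[
d\phi_t(\varphi)=D\phi_t(\varphi'')\,dt+G\,d\mathcal A_t(\varphi)+dM_t(\varphi),
\]
where $M(\varphi)$ is a Brownian motion with variance $2D\|\varphi'\|_{L^2}^2t$, and $\mathcal A_t(\varphi)$ is the limit of $\int_0^t\!\int\varphi'\,(\rho_\delta*\phi_u)^2dx\,du$. For centered polynomials $Z_t$, the Kipnis--Varadhan inequality holds with a universal constant:
\begin{equation}\label{eq:KV2}
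\Big\|\int Z_t(\phi_t)\,dt\Big\|^2\le C\int\|(-\cL_0)^{-1/2}Z_t\|^2dt .
\end{equation}
For a time-independent $Z$ of degree two, integrated over an interval, it holds in every $L^p$.

Put $\mathcal A_t^\delta(\varphi)=\int_0^t\langle\varphi';\phi_u,\phi_u\rangle_\delta\,du$. Over an interval of length $t$, the increments of $\mathcal A^\delta-\mathcal A$ are bounded in $L^p$ by $C_p\sqrt{\delta t}$, and those of $\mathcal A^\delta$ by $C_pt/\sqrt\delta$. By Kolmogorov's criterion, $\mathcal A^\delta\to\mathcal A$ in the H\"older norm of exponent $2/3$. Therefore It\^o's formula holds for cylindrical $F$, with Young integrals against $\mathcal A$, and these are the limits of the integrals against $\mathcal A^\delta$. For $w\in C_c^\infty(0,\infty)$ we obtain
\begin{equation}\label{eq:ito}
0=\int w'F(\phi_t)\,dt+\lim_{\delta\to0}\int w\,(\cL_0+G\cB^\delta)F(\phi_t)\,dt+\int w\,dM^F_t .
\end{equation}
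Here $M^F$ is a martingale with bracket $2D\iint|\sD_xF|^2dx\,dt$, and by \eqref{eq:KV2} the limit exists in $L^2$.

Fix a real $\varphi\in\cZ$ with $\|\varphi'\|_{L^2}=1$. Put $\varphi_R=\sqrt R\,\varphi(\cdot/R)$ and $Z^R=\int\varphi_R'(x)\mathsf T_xZ\,dx$. By linearity, \eqref{eq:ito} holds for $F^R$. Passing from $Z$ to $Z^R$ multiplies the Fourier kernels by $\widehat{\varphi_R'}(\sum_l\xi_l)$, and $|\widehat{\varphi_R'}|^2/2\pi$ is an approximate identity as $R\to\infty$. For large $R$ we have $J_\delta^R=\langle\varphi_R';\phi,\phi\rangle_\delta$.

Let $F$ be an $\eta$-corrector and $E_\delta=\ii\theta(F-J_\delta)-(\cL_0+G\cB^\delta)F$. The component of degree one of $E_\delta^R$ does not depend on $\delta$ and has $L^2$-norm $O(1/R)$. For the sum of the other components, the norm in \eqref{eq:KV2} converges to the left side of \eqref{eq:corr} as $\delta\to0$ and then $R\to\infty$. This follows by dominated convergence, because the kernels are $O(|\xi|)$ at the origin.

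Take $w(t)=K^{-1/2}\omega(t/K)e^{-\ii\theta t}$, where $\omega\in C_c^\infty(0,1)$ and $\|\omega\|_{L^2}=1$. Then \eqref{eq:KV2} and \eqref{eq:ito} give
\[
\int w\,d\phi_t(\varphi_R)=\int w\,d\Big(M_t(\varphi_R)+\frac G{\ii\theta}M_t^{F^R}\Big)+\mathcal R,\qquad
\limsup_{R\to\infty}\|\mathcal R\|\le C\big(\eta+|F|_0K^{-1/2}\big).
\]
The two martingales are uncorrelated, since $F$ has no component of degree one. Hence the second moment of the stochastic integral tends to $2D+2G^2\theta^{-2}|F|_1^2$.

On the other hand,
\[
\|\phi_t(\varphi_R)-\phi_u(\varphi_R)\|^2=\int\|\varphi_R(\cdot+x)-\varphi_R\|_{L^2}^2\,\mathsf S_G(|t-u|,dx)
\]
is bounded by $m_G(t-u)$ and converges to it. In particular $\sqrt{m_G}$ is subadditive, and hence locally bounded. For every $w\in C_c^\infty(0,\infty)$, integration by parts gives
\[
\lim_{R\to\infty}\Big\|\int w\,d\phi_t(\varphi_R)\Big\|^2=-\frac12\iint w'(t)w'(u)^*m_G(t-u)\,dt\,du=\frac1{2\pi}\int|\hat w|^2d\mu_G .
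\]
Thus $\mu_G$ is an even positive tempered measure. For our choice of $w$, the right side is the value at $\theta$ of the convolution of $\mu_G$ with an approximate identity. Let $K\to\infty$ and then $\eta\to0$. The convolution converges to $2D+2G^2\theta^{-2}|F_\infty|_1^2$. The convergence is locally uniform in $\theta\ne0$, because the same corrector serves for nearby $\theta$. Hence this continuous function is the density of $\mu_G$ away from the origin. By \eqref{eq:Lambda}, $|F_\infty|_1^2=2\Lambda_G(\theta)$. This proves Proposition~\ref{prop:corr}.\qed

\section{Proof of Theorem~\ref{thm:symbol}}\label{app:kpz}

Continuity and positivity were shown in Appendix~\ref{app:corr}. By \eqref{eq:scaling}, $\Lambda_G(\theta)=|\theta|^{3/2}\Lambda_{G|\theta|^{-1/4}}(1)$, which gives the behavior at infinity.

For $\theta\to0$, the asymptotics of $m_G$ alone would determine $\mu_G$ only after averaging in $\theta$. To obtain a pointwise statement we will also bound derivatives of $m_G$. By rescaling space and time we may assume $D=\frac12$ and $G=-\frac12$, and we drop the index $G$. Then $\phi=\partial_xh$ with $h=\log Z$, where
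\[
\partial_tZ=\tfrac12\partial_x^2Z+Z\dot W,\qquad Z(0,\cdot)=e^B,
\]
and $B$ is a two-sided Brownian motion. For $t\ge2$ we use the variables
\[
\lambda=(2/t)^{1/3},\qquad x=2w/\lambda^2 .
\]

\subsection{Known results}
We use the following four facts.

\smallskip\noindent\textbf{(K1)} \cite{BQS,GK}. Write $Z(t,0)=\int Z_0(t,y)e^{B(y)}dy$, where $Z_0$ is the random heat kernel. Then
\[
\mathsf S(t,dy)=E\big[Z_0(t,y)e^{B(y)}/Z(t,0)\big]dy,\qquad\Var h(t,x)=\int|x-y|\,\mathsf S(t,dy).
\]

\smallskip\noindent\textbf{(K2)} \cite{CG}. The variables $\lambda(h(t,0)+t/24)$, $t\ge2$, are bounded in every $L^p$.

\smallskip\noindent\textbf{(K3)} \cite[Theorem 2.17]{BCFV}. For fixed $w$, $\lambda(h(t,x)+t/24)$ converges in law as $t\to\infty$ to the Baik--Rains distribution with parameter $w$.

\smallskip\noindent\textbf{(K4)} \cite[Theorem 2.9]{BCFV}. For $0<b<1$, let $Z^b$ be the solution with initial data $\exp(B(y)+\lambda b\min(y,0))$. For $s\in\R$, put $Y_b=e^{-s/\lambda+x^2/2t+t/24}Z^b(t,x)$. Then
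\begin{equation}\label{eq:BCFV}
E\int_0^\infty e^{-u-Y_b/u}u^{\lambda b-1}du=\Gamma(\lambda b)\det(1-\mathsf K)_{L^2(\R_+)},
\end{equation}
where
\begin{gather*}
\mathsf K(y,y')=\iint U(z-\zeta)\frac{\mathcal G(z)}{\mathcal G(\zeta)}e^{\zeta y-zy'}\frac{d\zeta\,dz}{(2\pi\ii)^2},\\
U(z)=\frac{\lambda\pi}{\sin\lambda\pi z},\qquad
\mathcal G(z)=e^{z^3/3-sz}\,\frac{\Gamma(\lambda(w+b-z))}{\Gamma(\lambda(z-w))}.
\end{gather*}
The contours run upwards and cross the real axis between $w$ and $w+b$, with $\zeta$ to the left of $z$. At infinity they follow $\re\zeta=-1/(4\lambda)$ and $\re z=1/(4\lambda)$. We have written the Bessel function of \cite{BCFV} as an integral. We use the formula only when $|w|+1<1/(4\lambda)$, and then we take $\re\zeta<w+b/2<\re z$.

\subsection{The second moment}
Since $h(t,\cdot)$ has Brownian increments, (K2) implies
\begin{equation}\label{eq:moments}
\|\lambda(h(t,x)+t/24)\|_{L^p}\le C_p(1+|w|)^{1/2}.
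\end{equation}
We bound the tails of $\mathsf S$ by the usual tilting argument (compare \cite{BQS,EJS}). Let $w\ge1$ and $\tilde Z=\int Z_0(t,y)e^{B(y)+xy/t}dy$. By shear invariance, $\log\tilde Z$ has the law of $h(t,x)+x^2/2t$. Since $x^2/2t=w^2/\lambda$, (K1) and \eqref{eq:moments} give
\[
\mathsf S(t,(x,\infty))\le E\min\big\{1,e^{-x^2/t}\tilde Z/Z(t,0)\big\}\le C_pw^{-p}.
\]
Consequently
\begin{equation}\label{eq:c}
c(\lambda,w):=\lambda^2\Var h(t,x)-2|w|=2\lambda^2\int(y-|x|)_+\mathsf S(t,dy)\le C_p(1+|w|)^{-p}.
\end{equation}
Integration in $w$ gives
\begin{equation}\label{eq:mI}
m(t)=2\lambda^{-4}I(\lambda),\qquad I(\lambda)=\int c(\lambda,w)\,dw .
\end{equation}
By (K3), \eqref{eq:moments} and \eqref{eq:c}, $I(\lambda)\to2\mk$ as $\lambda\to0$. Undoing the rescaling, we obtain for general $D$ and $G\neq0$
\begin{equation}\label{eq:masym}
m_G(t)\sim m_*t^{4/3},\qquad m_*=\mk\big(2\sqrt2\,|G|\big)^{4/3}.
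\end{equation}

\subsection{Regularity in time}
Let $E_1,E_2$ be standard exponential variables, independent of each other and of $h$. Put
\[
X=\lambda\big(h(t,x)+t/24+x^2/2t-\log(E_1E_2)\big),
\]
so that $\Var X=c(\lambda,w)+2|w|+\lambda^2\pi^2/3$.

\begin{lemma}\label{lem:analytic}
Let $1\le M\le1/(100\lambda_0)$ and $|w|,|s|\le M$. The function $\lambda\mapsto\mathbb P(X\le s)$ extends holomorphically to the disc $|\lambda-\lambda_0|<\lambda_0/10$, where it is bounded by $\exp(CM^8)$.
\end{lemma}

\begin{proof}
As $b\downarrow0$, $\lambda$ times the left side of \eqref{eq:BCFV} converges to
\[
\Xi(s)=\lambda E\int_0^\infty e^{-u-Y_0/u}\,\frac{du}u .
\]
Indeed, the inner integral is at most $C(1+(\log Y_b)_-)$, and $Y_b$ is decreasing in $b$. The negative part of $\log Y_b$ is integrable by Jensen's inequality for the endpoint measure and (K1). Differentiation gives $\Xi'(s)=\mathbb P(E_1E_2>Y_0)=\mathbb P(X\le s)$. By Cauchy's estimate, it suffices to extend and bound $\Xi$ for complex $|s|\le M+1$.

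Carrying out the integrations over $\R_+$ in the Fredholm series, we get
\begin{equation}\label{eq:series}
\det(1-\mathsf K)=\sum_{m\ge0}\frac{(-1)^m}{m!^2}\int\det\big[U(z_j-\zeta_l)\big]\det\Big[\frac1{z_j-\zeta_l}\Big]\prod_{j=1}^m\frac{\mathcal G(z_j)\,dz_j\,d\zeta_j}{(2\pi\ii)^2\mathcal G(\zeta_j)} .
\end{equation}
Move the contours to the lines $\re z=M+3$ and $\re\zeta=-M-3$. The only poles crossed are $z=w+b$ and $\zeta=w$. Each variable is now integrated against a measure that consists of a density on a line and one atom. The weights of the atoms are $b/\Gamma(1+\lambda b)$ times exponential factors.

Now let $\lambda$ lie in the disc and let $b$ be complex, $|b|<2$. If $|\re u|\le2M+6$, then $\lambda u$ is at distance at least $1/2$ from the nonzero integers. By Stirling's formula, the densities are therefore bounded by $\exp(CM^3-y^2)$, where $y$ is the imaginary part of the variable. The weights of the atoms are bounded by $|b|e^{CM^3}$. The entries of the two determinants are bounded, except those joining the two atoms, which have a simple pole at $b=0$. Each atom can be used at most once, so these poles are canceled by the weights. By Hadamard's inequality, \eqref{eq:series} is holomorphic in $(\lambda,b,s)$.

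It follows that $\lambda\Gamma(\lambda b)\det(1-\mathsf K)$ has at most a simple pole at $b=0$. For real $\lambda$ and $s$ it has the finite limit $\Xi(s)$ there, so there is no pole, and $\Xi(s)$ is its mean over the circle $|b|=1$. This mean is the required extension. It remains to bound the determinant for $|b|=1$.

The series \eqref{eq:series} equals $\det(1-\mathsf U\mathsf V)$. Here $\mathsf U$ and $\mathsf V$ act between the $L^2$-spaces of the total variations of the two measures, and up to phases their kernels are $U(z-\zeta)$ and $1/(z-\zeta)$. Their norms are at most $e^{CM^3}$. Given an integer $K$, approximate $\mathsf V$ as follows. Keep the atom in $z$, and discard $|\im z|>K$. On each of the $2K$ remaining unit segments, replace the kernel by its Taylor polynomial of degree $K^2$ in $z$ at the midpoint. This operator has rank at most $CK^3$ and differs from $\mathsf V$ by at most $e^{CM^3-K^2/2}$ in norm. Hence the singular values of $\mathsf U\mathsf V$ satisfy $s_m\le\exp(CM^3-cm^{2/3})$, and
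\[
|\det(1-\mathsf U\mathsf V)|\le\prod_m(1+s_m)\le\exp(CM^8).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:split}
One can write $m=m_1+m_2$, where $m_2$ is integrable and $m_1$ is even, smooth, zero near the origin, and satisfies $|m_1^{(j)}(t)|\le C|t|^{4/3-j}$ for $0\le j\le3$.
\end{lemma}

\begin{proof}
We use the following consequence of the two-constants theorem. Let $f$ be holomorphic in the unit disc, with $|f|\le e^K$ there and $|f|\le\eta\le1$ on $(-1,1)$, where $K\ge1$. Then $|f(z)|\le\eta\exp(C|z|(K+|\log\eta|))$, and Cauchy's estimate gives
\begin{equation}\label{eq:two}
|f^{(j)}(0)|\le C_j\,\eta\,(K+|\log\eta|)^j .
\end{equation}

For $M=1,2,4,\dots$, let $X^M=\max\{-M^3,\min\{X,M^3\}\}$ and
\[
I_M(\lambda)=\int_{-M}^M\big(\Var X^M-2|w|-\lambda^2\pi^2/3\big)dw,\qquad I_{1/2}=0 .
\]
For $|w|\le M$, \eqref{eq:moments} gives $\|X\|_{L^p}\le C_pM^2$. Together with \eqref{eq:c}, this yields $|I_M-I|\le C_pM^{-p}$, uniformly in $\lambda\le1$. The moments of $X^M$ are obtained by integrating $\mathbb P(X\le s)$ over $|s|\le M^3$. So if $\lambda_0M^3\le1/100$, Lemma~\ref{lem:analytic} shows that $I_M$ extends to the disc and is bounded there by $\exp(CM^{24})$. Applying \eqref{eq:two} with $p$ large, we get
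\[
\big|(\lambda\partial_\lambda)^j(I_M-I_{M/2})\big|\le C/M\qquad(j\le3,\ \lambda M^3\le1/100).
\]

Let $\omega$ be smooth on $[0,\infty)$, equal to one near $0$, and supported in $[0,1/100)$. Put
\[
\tilde I(\lambda)=\sum_M\omega(\lambda M^3)\big(I_M-I_{M/2}\big)(\lambda).
\]
Then $|(\lambda\partial_\lambda)^j\tilde I|\le C$ for $j\le3$, and $|I-\tilde I|\le C_p\lambda^p$. In view of \eqref{eq:mI}, we can take $m_1=2\lambda^{-4}\tilde I(\lambda)$, extended by zero to $t<2$ and then to an even function.
\end{proof}

\subsection{Conclusion}
Lemma~\ref{lem:split} is invariant under rescaling, so we return to general $D$ and $G$. The function $m_2$ contributes $O(\theta^2)$ to $\mu_G(\theta)$. For $\theta>0$, an integration by parts and a change of variables give
\[
\theta^{1/3}\mu_G(\theta)=-\int_0^\infty\theta^{-5/3}m_1'''(u/\theta)\sin u\,du+o(1).
\]
The function $\theta^{-5/3}m_1'''(u/\theta)$ is bounded by $Cu^{-5/3}$. By \eqref{eq:masym}, as $\theta\to0$ it converges in the sense of distributions on $(0,\infty)$ to $m_*(u^{4/3})'''=-\frac8{27}m_*u^{-5/3}$. Since $u^{-5/3}\sin u$ is integrable, we conclude that
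\[
\lim_{\theta\downarrow0}\theta^{1/3}\mu_G(\theta)=\frac8{27}m_*\int_0^\infty u^{-5/3}\sin u\,du=\frac{2\,\Gamma(1/3)}{3\sqrt3}\,m_* .
\]
Insert this in \eqref{eq:Lambda} and use $4G^2=\frac12(2\sqrt2\,|G|)^2$. This proves Theorem~\ref{thm:symbol}.\qed

\end{document}
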